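# On Primitive Renormalization and Fibers of Polynomial Julia Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a priori bounds for primitive renormalizations of complex polynomials with any number of critical points. Suppose that a cycle of pairwise disjoint little Julia sets contains all critical values. Then each of these sets is surrounded by an annulus which avoids the others and whose modulus is bounded below in terms of the degree alone. Nothing is assumed about the period or the combinatorics. It follows that nested primitive little Julia sets of an arbitrary polynomial shrink to points. If every critical orbit falls into such a nest, then the Julia set is locally connected and all its fibers are trivial.

## 1. Introduction

The *fiber* of a point in a Julia set consists of the points which cannot be separated from it by a pair of rational rays landing together. Schleicher [S] showed that the fibers of a unicritical polynomial are trivial (that is, single points) if and only if those of its renormalizations are. Finitely many renormalizations are therefore harmless, and the real question is what happens when there are infinitely many.

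Douady and Hubbard found infinitely renormalizable quadratic polynomials whose Julia sets are not locally connected (see [M2]). Their little Julia sets touch each other. In the *primitive* case, where the little Julia sets are disjoint, it has long been expected that they stay a definite conformal distance apart. Such estimates are called *a priori bounds*; see [DL1] and [D] for the conjecture and its history.

Bounds are known for real maps [LvS, LY, CvST]. For complex quadratic polynomials they have been established under various combinatorial conditions:

- high type, by Lyubich [L];
- bounded primitive type, by Kahn [K];
- the decoration, molecule and elephant eye conditions, by Kahn and Lyubich [KL1, KL2];
- parabolically bounded type, by Kahn, Kapiamba and Lyubich [KKL];
- all bounded types, by Dudko and Lyubich [DL2].

For complex polynomials with several critical points, Kozlovski and van Strien [KvS] proved local connectivity in the finitely renormalizable case without indifferent cycles. In this paper we obtain bounds for all primitive combinatorics, in every degree and with any number of critical points.

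In Section 2, we state the main result (Theorem 2.3) and introduce coordinates around the little Julia sets. If the bounds fail, then these sets face each other across long thin strips, which are described in Section 3. In Section 4, we show that a bounded number of returns keeps most crosscuts of a strip small. The degrees of the return maps grow exponentially with the period, but the number of their critical values grows only linearly, and only this number matters. In Section 5, the maximum principle shows that some strip must then be periodic, which is impossible. Section 6 contains the applications to Julia sets (Theorems 6.2 and 6.3).

The plan of assuming degeneration and studying the resulting strips is Kahn's [K], and Section 3 is a version of his canonical rectangles. Periodic arcs appear as the obstruction to bounds in [K], [DL2] and [DLu]. Our use of extreme points is related to the Wave Lemma of [DL2]. Lemma 4.1 is an elementary variant of a lemma of Benjamini and Schramm [BS, Lemma 2.3]. For quadratic polynomials, the passage from bounds to local connectivity is due to Hu and Jiang (see [J]).

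We prove nothing about nests in which all but finitely many renormalizations are of satellite type, and nothing about fibers in parameter space.

## 2. Little Julia Sets and Their Collars

Throughout, $f$ is a polynomial of degree $d\ge2$ with Julia set $J$. We use polynomial-like maps and the Straightening Theorem from [DH], and the basic facts on Julia sets from [M1]. The *width* of a family of curves is the reciprocal of its extremal length.

**Definition 2.1 (Primitive Cycles).** A *little Julia set* of $f$ is a connected filled-in Julia set $K_0$ of a polynomial-like restriction, of degree at least two, of some iterate $f^p$. The sets $K_j=f^j(K_0)$, $j\in\mathbb Z/p$, form its *cycle*. The cycle is *primitive* if they are pairwise disjoint.

The set $K_0$ is a component of $f^{-p}(K_0)$. Hence every $K_j$ is a full continuum and a component of $f^{-1}(K_{j+1})$. Pulling back a thin polynomial-like neighborhood of $K_0$ shows that every $K_j$ is a little Julia set. For the bounds we need only part of this structure.

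**Definition 2.2 (Admissible Cycles).** Let $p\ge2$. Pairwise disjoint non-degenerate full continua $K_j$, $j\in\mathbb Z/p$, form an *admissible cycle* if each $K_j$ is a component of $f^{-1}(K_{j+1})$ and if $\mathcal K=\bigcup K_j$ contains all finite critical values of $f$.

The domain $X=\mathbb C\setminus\mathcal K$ is a hyperbolic surface with $p$ funnels and one cusp. The *collar* $A_j$ is the annulus between $K_j$ and the simple closed geodesic surrounding $K_j$ alone. The collars are pairwise disjoint.

**Theorem 2.3 (Uniform A Priori Bounds).** *For every $d\ge2$ there is a number $\mu>0$ such that all collars of all admissible cycles of polynomials of degree $d$ have modulus at least $\mu$.*

REMARK. The condition on critical values is no restriction for infinitely renormalizable maps: it can always be achieved by straightening. This will be done in Section 6.

We now introduce coordinates. Let $\Sigma=\{0<\operatorname{Im}w<1\}$. For each $j$, choose a universal covering $\pi_j\colon\Sigma\to X$ under which the lower half $H_0=\{0<\operatorname{Im}w<1/2\}$ covers $A_j$, with deck transformation $w\mapsto w+L_j$. Then $\operatorname{mod}A_j=1/(2L_j)$, and $\mathbb R/L_j\mathbb Z$ is the circle of prime ends of $K_j$. Our goal is an upper bound for $L=\max_jL_j$.

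Let $d_j$ be the degree of $f$ near $K_j$ and let $D=\prod d_j$. Since $\sum(d_j-1)\le d-1$, we have $D\le2^{d-1}$. The set $f^{-1}(X)$ is a subdomain of $X$, and $f\colon f^{-1}(X)\to X$ is a covering. The inverse branch along the collar therefore lifts to a holomorphic map $\iota_j\colon\Sigma\to\Sigma$ with
$$f\circ\pi_j\circ\iota_j=\pi_{j+1},\qquad \iota_j(w+d_jL_{j+1})=\iota_j(w)+L_j .$$
Because $K_j$ is an entire component of $f^{-1}(K_{j+1})$, we have $\operatorname{Im}\iota_j(w)\to0$ as $\operatorname{Im}w\to0$. So $\iota_j$ extends across $\mathbb R$ by reflection, and the maximum principle gives
$$\operatorname{Im}\iota_j(w)\le\operatorname{Im}w\ \text{ on }\Sigma,\qquad 0<\iota_j'\le1\ \text{ on }\mathbb R. \tag{1}$$
In particular, the pull-back of $A_{j+1}$ around $K_j$ lies in $A_j$, and $L_j\le d_jL_{j+1}$. Going around the cycle, we obtain $L/D\le L_j\le L$ for all $j$.

Put $g=f^p$ and $\kappa_j=\iota_j\circ\iota_{j+1}\circ\dots\circ\iota_{j+p-1}$. Then $g^k\circ\pi_j\circ\kappa_j^k=\pi_j$, and $\pi_j\circ\kappa_j^k$ is a universal covering of $g^{-k}(X)$. Its restriction to $H_0$ is a universal covering of the pulled back collar, with period $D^kL_j$. It follows that $\kappa_j^k$ is univalent on $\{|\operatorname{Im}w|<1/2\}$.

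The inverse $\varphi_j$ of $\kappa_j|_{\mathbb R}$ describes the action of $g$ on the prime ends of $K_j$. It satisfies
$$\varphi_j'\ge1,\qquad \varphi_j(x+L_j)=\varphi_j(x)+DL_j. \tag{2}$$

## 3. Strips

In this section, we assume that all $L_j\ge1$.

The $\pi_j$-preimages of the collars are pairwise disjoint hyperbolic half planes in $\Sigma$. Their complement $\mathcal H$ is the convex hull of the limit set of the deck group. One of the half planes is $H_0$. Each of the others, say $H_T$, rests on an interval $T+i$ of the upper boundary line. We call $T\subset\mathbb R$ a *gap* at $K_j$. It is bounded, since it is disjoint from $T+L_j$. If $H_T$ covers $A_l$, we say that $T$ *leads to* $K_l$; the case $l=j$ is allowed.

Far from the ends of a long gap, $H_T$ is very close to the upper half of $\Sigma$. Fix $\varepsilon_0>0$ so small that no point is within hyperbolic distance $3\varepsilon_0$ of three disjoint half planes. Then there is an absolute constant $C_0\ge1$ such that the following holds for all $x\in T$ at distance at least $C_0$ from the ends of $T$:

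- the point $x+i/2$ is within distance $\varepsilon_0$ of $H_T$;
- the nearest point projection to $\mathcal H$ sends the segment $x+i(0,1)$ to within $\varepsilon_0$ of $x+i/2$;
- at $x+i$, the change from the boundary coordinate $x$ to the prime end coordinate of $K_l$ has derivative at least $1/2$ in absolute value.

These points $x$ form an interval $B$, possibly empty. We call $B+i(0,1)$ a *strip* with *base* $B$, and we call $K_j$ and $K_l$ its *walls*. For $x\in B$, the arc $e_x=\pi_j(x+i(0,1))$ is a *crosscut*.

By the choice of $\varepsilon_0$, strips which are not translates of each other by multiples of $L_j$, or which are based at different $K_j$, have disjoint sets of prime ends as their top sides.

**Lemma 3.1 (Strips Are Embedded).** *The map $\pi_j$ is injective on every strip.*

PROOF. Let a deck transformation $\gamma$ send a point of the strip over $x$ to a point over $x'$. It commutes with the projection to $\mathcal H$, so $\gamma(x+i/2)$ is within $2\varepsilon_0$ of $x'+i/2$. By the choice of $\varepsilon_0$, it permutes $H_0$ and $H_T$. It thus fixes the midpoint of the shortest segment between them, and must be the identity. □

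**Lemma 3.2 (There Are Few Strips).** *Let $N_j$ be the number of intervals $[n,n+1]$, with $n\in\mathbb Z$ and $0\le n<L_j$, which are not contained in a gap at $K_j$. Then $\sum_jN_j\le Cp$ for an absolute constant $C$.*

PROOF. Each such interval contains a point $x$ for which $x+i$ is in the limit set. Then $\mathcal H$ contains the ideal triangle with vertices $-\infty$, $+\infty$ and $x+i$. So it contains a ball of definite radius at bounded distance from $x+i/2$.

A point of $\mathcal H$ is at bounded distance from only boundedly many of the disjoint half planes, and from only a bounded length of the boundary of each. Hence our balls project to the convex core of $X$ with bounded total multiplicity. The area of the convex core is $2\pi(p-1)$. □

**Lemma 3.3 (No Periodic Strips).** *Let $\iota(w)=\kappa_j^s(w+nL_j)$ with $s\ge1$ and $n\in\mathbb Z$, and let $T$ be a gap at $K_j$. Then there is no path $\sigma$ in $\Sigma$ such that both $\sigma$ and $\iota(\sigma)$ end on $T+i$.*

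PROOF. Suppose there is such a path, and let $T$ lead to $K_l$. Then $\pi_j\circ\iota$ maps $H_T$ onto the component of $g^{-s}(A_l)$ adjacent to $K_l$, which lies in $A_l$. Thus $\iota(H_T)\subset H_T$, and $\iota$ extends to $T+i$ and maps this interval into itself.

The double of $\Sigma$ along $\mathbb R$ and $T+i$ is an annulus of finite modulus. By reflection, $\iota$ extends to a holomorphic self-map of this annulus which is homotopic to the identity. Such a map is a rotation. Hence $\iota(\Sigma)=\Sigma$ and $g^{-s}(X)=X$.

It follows that $f^{-1}(K_{m+1})=K_m$ for every $m$. Then each of the $p\ge2$ disjoint sets $K_m$ contains all $d-1$ critical points, which is absurd. □

## 4. Critical Values and Images of Crosscuts

We begin with two lemmas which involve no dynamics.

**Lemma 4.1 (Few Disks See Two Points).** *Let $V\subset\mathbb C$ be finite and let $R\ge1$. In any family of pairwise disjoint disks $B(a,r)$, at most $C(R)\,|V|$ disks satisfy $\operatorname{diam}\bigl(V\cap B(a,Rr)\bigr)\ge r/R$.*

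PROOF. Enumerate $V$ so that each $v_n$ has the largest possible distance $\delta_n$ from $\{v_1,\dots,v_{n-1}\}$, and put $\delta_1=\infty$. For every $\delta>0$, the points with $\delta_n\ge\delta$ are $\delta$-dense in $V$.

For a disk as in the statement, take $\delta=r/(3R)$. We find two different points of $B(a,2Rr)$ with $\delta_n\ge\delta$. The later one satisfies $r/(3R)\le\delta_n\le4Rr$, and we assign the disk to it.

The disks assigned to $v_n$ are disjoint, have radii comparable to $\delta_n$, and are centered within distance $6R^2\delta_n$ of $v_n$. So their number is bounded in terms of $R$. □

**Lemma 4.2 (One Cluster of Critical Values).** *Let $G_n$ be polynomials which converge on some disk to a non-constant map $G$. Suppose that there is a point $w_0$ such that every compact subset of $\mathbb C\setminus\{w_0\}$ contains critical values of only finitely many $G_n$. Then the $G_n$ are locally uniformly bounded on $\mathbb C$.*

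PROOF. Consider the open set where the sequence is locally bounded, and let $\Omega$ be its component containing the given disk. By Vitali's theorem, $G_n\to G$ on $\Omega$.

Let $\Delta\Subset\mathbb C\setminus\{w_0\}$ be a disk and let $\zeta\in\Omega$ with $G(\zeta)\in\Delta$. Then $G'(\zeta)\ne0$ by Hurwitz' theorem. For large $n$, the inverse branch of $G_n$ sending $G_n(\zeta)$ to $\zeta$ is univalent on $\Delta$. By Koebe's theorem, these branches converge to a univalent map. Its image lies in $\Omega$, and it is an inverse branch of $G$.

Hence $\Omega\setminus G^{-1}(w_0)$ is a connected covering space of $\mathbb C\setminus\{w_0\}$. It is thus conformally $\mathbb C$ or $\mathbb C^*$, so it omits at most one point of the plane. By the maximum principle, $\Omega=\mathbb C$. □

From now until the end of the proof of Theorem 2.3, we consider a sequence of polynomials of degree $d$ with admissible cycles for which $L\to\infty$. We may assume that $D$ is constant. The periods $p$ are arbitrary, and the symbol $o(\cdot)$ refers to this sequence. We also fix an integer $M$, to be specified in Section 5 in terms of $d$ and $D$.

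For $y\in\mathbb R$, put
$$a_j(y)=\pi_j(y+i/4),\qquad r_j(y)=|\pi_j'(y+i/4)| .$$
Call $y$ *clean* if the critical values of $g^M$ in $B(a_j(y),Rr_j(y))$ form a set of diameter less than $r_j(y)/R$.

The map $g^M$ has at most $dMp$ critical values. Let $j$ vary, and let $y$ run through a progression of step one in $[0,L_j-1]$. Then the disks $B(a_j(y),r_j(y)/16)$ are pairwise disjoint by Koebe's theorem. We apply Lemma 4.1 and integrate over the progressions. The points which are not clean have total measure at most $C'(R)\,dMp$ in the $p$ circles $\mathbb R/L_j\mathbb Z$. We let $R\to\infty$ so slowly that this is $o(pL)$.

By this estimate and Lemma 3.2, all indices $j$ with at most $p/(10D)$ exceptions have the following two properties:

- $N_j\le N$, where $N$ depends only on $D$;
- the points of $\mathbb R/L_j\mathbb Z$ which are not clean have measure $o(L)$.

We call these indices *typical*. At a typical index there are at most $N$ strips modulo $L_j$, and their bases cover the circle up to a set of bounded measure.

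**Proposition 4.3 (Most Crosscuts Stay Small).** *Let $j$ be typical and let $1\le k\le M$. For all $x\in\mathbb R/L_j\mathbb Z$ outside a set of measure $o(L)$, both $x$ and $y=\varphi_j^k(x)$ lie in bases of strips, and $\operatorname{diam}g^k(e_x)$ is smaller than the diameter of either wall of the strip over $y$.*

PROOF. We drop the index $j$. By (2), the $\varphi^k$-preimage of a set of measure $m$ on the circle has measure at most $D^km$. So we may assume that $x$ and $y$ lie in bases and that $y$ is clean.

For a continuum $K$, the curves issuing from $K$ with diameter at least $\varepsilon\operatorname{diam}K$ form a family of width at most $C/\varepsilon^2$; to see this, use the Euclidean metric on the $(\operatorname{diam}K)$-neighborhood of $K$. By Lemma 3.1, the crosscuts over a measurable subset of a base have width equal to its measure. Letting $\varepsilon\to0$ slowly, we may therefore assume that
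$$r(y)\le16\operatorname{diam}e_y=o(\operatorname{diam}K) \tag{3}$$
for both walls $K$ of the strip over $y$.

Now fix a large number $\Lambda$ and require
$$(\varphi^k)'(x)\le\Lambda,\qquad \operatorname{diam}e_x\le\Lambda\,r(x). \tag{4}$$
The first condition fails on a set of measure at most $D^ML/\Lambda$. The crosscuts over a unit interval which violate the second condition all cross one round annulus with ratio of radii $\Lambda/C$. So the second condition fails on a set of measure at most $CL/\log\Lambda$.

We claim that under these assumptions
$$\operatorname{diam}g^k(e_x)=O(r(y)), \tag{5}$$
with a constant that may depend on $\Lambda$. Take any sequence of points $x$ satisfying the assumptions, and consider the polynomials
$$G(\zeta)=\frac{g^k\bigl(a(x)+r(x)\zeta\bigr)-a(y)}{r(y)} .$$
The map $\kappa^k$ is real symmetric and univalent on $B(y,1/2)$. It sends $y$ to $x$ with derivative between $1/\Lambda$ and $1$. By Koebe's theorem, $\kappa^k(y+i/4)$ lies in $H_0$ at bounded hyperbolic distance from $x+i/4$, with imaginary part at most $1/4$, and the derivative of $\kappa^k$ there is comparable to one.

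We apply Koebe's theorem also to $\pi$ on the collar and use $g^k\circ\pi\circ\kappa^k=\pi$. It follows that, along a subsequence, the polynomials $G$ converge on some disk to a univalent map.

The critical values of $g^k$ are among those of $g^M$. Since $y$ is clean and $R\to\infty$, a further subsequence satisfies the hypothesis of Lemma 4.2. So the polynomials $G$ are uniformly bounded on $|\zeta|\le\Lambda$. This proves (5).

By (3) and (5), the proposition holds outside a set of measure $\bigl(D^M/\Lambda+C/\log\Lambda+o(1)\bigr)L$. Since $\Lambda$ is arbitrary, we are done. □

## 5. Proof of the A Priori Bounds

The return map has degree $D$ on each circle of prime ends, so one might expect it to wrap every long interval around the circle. The next lemma says that small crosscuts prevent this.

Let $Z$ be one of the sets $K_j$ or a union of two of them. Choose two points of $Z$ at distance $\operatorname{diam}Z$, and extend the segment between them to a line. The two open half lines outside the segment are disjoint from $Z$; we call them the *escape lines* of $Z$. A set of diameter less than $\operatorname{diam}Z$ misses at least one of them. So among any three such sets, two miss the same escape line.

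**Lemma 5.1 (No Wrapping).** *Let $\Gamma$ be an escape line starting on $K_m$, and let $Q$ be a bounded open set with $g^k(\partial Q)\cap\Gamma=\emptyset$. Suppose that $Q$ contains the $\pi_m$-image of a one-sided neighborhood of an open interval $I\subset\mathbb R$. Then $|\varphi_m^k(I)|\le L_m$.*

PROOF. The set $g^k(Q)$ is bounded and open, and its boundary lies in $g^k(\partial Q)$. So it is disjoint from the unbounded connected set $\Gamma$. If $|\varphi_m^k(I)|>L_m$, then $g^k(Q)$ would contain all points of $X$ sufficiently close to $K_m$, and hence would meet $\Gamma$. □

PROOF OF THEOREM 2.3. We have to show that the sequence from Section 4 does not exist. Put
$$\varepsilon_1=\frac1{4DN},\qquad \varepsilon_2=\frac{\varepsilon_1}{16(N+1)},\qquad \eta=\frac{\varepsilon_2^2}{1000},\qquad M=\lceil2/\eta\rceil^2 .$$
Recall that $N$ does not depend on $M$. Everything below is asserted for sufficiently large $L$.

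*Step 1: a long strip between typical walls.* Call a strip *long* if its base has length at least $\varepsilon_1L$. At a typical index, the long strips have total length at least $L/(2D)$. Summing over the typical indices gives at least $pL/(4D)$.

On their opposite walls, these strips occupy disjoint intervals of total length at least $pL/(8D)$. The circles at the non-typical indices have total length at most $pL/(10D)$. So there is a long strip both of whose walls have typical indices.

*Step 2: an interval which does not wrap.* Let $Z$ be the union of the walls of this strip. By Proposition 4.3, the strip has three crosscuts, over points at mutual distances at least $\varepsilon_1L/4$, whose $g^M$-images have diameters less than $\operatorname{diam}Z$. Two of these images miss the same escape line $\Gamma$ of $Z$.

Let $Q$ be the projection of the part of the strip between these two crosscuts. Its boundary lies in $Z$ and in the two crosscuts, so $g^M(\partial Q)$ misses $\Gamma$. We apply Lemma 5.1 to the wall on which $\Gamma$ starts, which we now call $K_j$. The index $j$ is typical, and we obtain an interval $I_0$ with
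$$|I_0|\ge\varepsilon_1L/8,\qquad |\varphi_j^M(I_0)|\le L_j .$$

*Step 3: an almost periodic strip.* By (2), the $M+1$ intervals $\varphi_j^k(I_0)$, $0\le k\le M$, have lengths between $\varepsilon_1L/8$ and $L_j$. For two of them, the left ends modulo $L_j$ and the lengths both differ by at most $\eta L/2$. Let $I$ be the earlier one. There are then $s\in\{1,\dots,M\}$ and $n\in\mathbb Z$ such that $h=\varphi_j^s-nL_j$ moves both ends of $I$ by at most $\eta L$. Since $h'\ge1$, we have
$$|h(x)-x|\le\eta L\qquad\text{for all }x\in I. \tag{6}$$
The inverse of $h$ extends to $\Sigma$ as $\iota(w)=\kappa_j^s(w+nL_j)$.

As $j$ is typical, $I$ meets the base of some strip in an interval $I'$ of length $\ell\ge\varepsilon_2L$. Let $T$ be the gap containing this base, and suppose that it leads to $K_l$. Let $I''$ be the middle third of $I'$. By (6), $h(I'')$ lies in $I'$ at distance at least $\ell/4$ from its ends.

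*Step 4: a preimage of $K_l$ runs along the strip.* For $x\in I''$, let $t(x)\in(0,1]$ be the largest number such that $\pi_j\bigl(x+i(0,t(x))\bigr)$ avoids $g^{-s}(\mathcal K)$. The union of these segments is simply connected, and $\pi_j\circ\iota$ is a covering of $g^{-s}(X)$. So $\iota$ has a univalent inverse branch on this union which extends $h$.

This branch maps the segment over $x$ to an arc $\sigma_x\subset\Sigma$ starting at $h(x)$. The projection of $\sigma_x$ tends to a point of $\mathcal K$, so $\sigma_x$ ends at a point of $\partial\Sigma$. This point is not on $\mathbb R$, because $\iota(\mathbb R)=\mathbb R$. By conformal invariance, for every measurable $E\subset I''$,
$$\operatorname{width}\{\sigma_x:x\in E\}=\int_E\frac{dx}{t(x)}\ge|E| . \tag{7}$$

An arc $\sigma_x$ which does not end on $T+i$ must run lengthwise through one of two rectangles of length $\ell/4$ and height one. By (7), this happens for a set of $x$ of measure at most $8/\ell$.

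For all other $x$, Lemma 3.3 gives $t(x)<1$. For these $x$, the point $\pi_j(x+it(x))$ lies on the component $K'$ of $g^{-s}(K_l)$ which is adjacent to $\pi_j(\iota(H_T))$. This component does not depend on $x$. It meets $X$, and all $K_m$ are components of $g^{-s}(\mathcal K)$. So $K'$ is disjoint from $\mathcal K$.

By Proposition 4.3, we can choose three such points of $I''$, at mutual distances at least $\ell/12$, with $\operatorname{diam}g^s(e_x)<\operatorname{diam}K_l$. For two of them, say $x_1<x_2$, these images miss the same escape line $\Gamma'$ of $Z=K_l$. Put $\ell'=x_2-x_1\ge\varepsilon_2L/12$, and consider the rectangle $\mathcal R=(x_1,x_2)+i(0,1)$.

We claim that $\pi_j^{-1}(K')$ separates the bottom of $\mathcal R$ from its top. Suppose that a path in $\mathcal R\setminus\pi_j^{-1}(K')$ joins them. Lift it under $\iota$, starting in the bounded region between $\sigma_{x_1}$ and $\sigma_{x_2}$.

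- The lift cannot cross these two arcs, because $\iota$ maps them into the sides of $\mathcal R$.
- It cannot accumulate on $T+i$, because the projected path would then accumulate on $K'$.
- It cannot return to $\mathbb R$, because $\iota(\mathbb R)=\mathbb R$.

So after leaving $\mathbb R$ the lift stays in a compact subset of $\Sigma$, and the path cannot reach the top of $\mathcal R$. This proves the claim.

*Step 5: the contradiction.* Let $Q'$ be the projection of the component of $\mathcal R\setminus\pi_j^{-1}(K')$ adjacent to the top. By the claim,
$$\partial Q'\subset K_l\cup K'\cup e_{x_1}\cup e_{x_2},$$
so $g^s(\partial Q')$ misses $\Gamma'$. View the top of $\mathcal R$ as an interval of prime ends of $K_l$. By Lemma 5.1, its image under $\varphi_l^s$ has length at most $L$.

The curves in $\Sigma$ which join a real interval of length $b$ to the upper boundary line have width at most $b+2$. By (6) and (7), this gives
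$$\int_{x_1}^{x_2}\frac{dx}{t(x)}\le\ell'+2\eta L+2\le\ell'+3\eta L .$$

We argue in the same way from the other wall. Follow the crosscut $e_x$ from $K_l$ until it first meets $g^{-s}(\mathcal K)$. For $x_1<x<x_2$, this piece has height at most $1-t(x)$ in $\mathcal R$, because every vertical segment meets $\pi_j^{-1}(K')$. In the coordinate of $K_l$, these pieces lift under $\kappa_l^s$ to arcs which join an interval of length at most $L$ to the upper boundary line. Hence
$$\int_{x_1}^{x_2}\frac{dx}{1-t(x)}\le L+2\le2L .$$

By the Cauchy–Schwarz inequality,
$$\ell'=\int_{x_1}^{x_2}t+\int_{x_1}^{x_2}(1-t)\ \ge\ \frac{\ell'^2}{\ell'+3\eta L}+\frac{\ell'^2}{2L}.$$
This implies $\ell'^2\le6\eta L^2<(\varepsilon_2L/12)^2$, contrary to the choice of $x_1$ and $x_2$. □

The theorem yields a priori bounds in their usual form.

**Corollary 5.2 (Complex Bounds).** *Let $K_j$ belong to an admissible cycle with $D\ge2$. Put $W_j=K_j\cup A_j$, and let $W_j'$ be the component of $f^{-p}(W_j)$ containing $K_j$. Then $f^p\colon W_j'\to W_j$ is polynomial-like, and $\operatorname{mod}(W_j\setminus\overline{W_j'})$ is bounded below in terms of $d$ alone.*

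PROOF. By (1), the harmonic function $\operatorname{Im}w-\operatorname{Im}\kappa_j(w)$ is non-negative on $\Sigma$. It has period $DL_j$. The function $\kappa_j(w)-w/D$ is periodic and real on $\mathbb R$, so the mean of $\operatorname{Im}w-\operatorname{Im}\kappa_j(w)$ on the line $\operatorname{Im}w=1/2$ is $(1-1/D)/2\ge1/4$.

Since $DL_j$ is bounded, Harnack's inequality bounds the function below on this line by some $c=c(d)>0$. Thus $W_j\setminus\overline{W_j'}$ contains the projection of $\{1/2-c<\operatorname{Im}w<1/2\}$, which has modulus $c/L_j$. □

## 6. Fibers of Julia Sets

In this section, $f$ is again an arbitrary polynomial. We will use two standard facts.

- For every $r>0$ there is an integer $n$ such that $f^n$ maps every disk of radius $r$ centered on $J$ over all of $J$. Consequently, the diameters of all forward images of such disks have a positive lower bound depending only on $r$ and $f$.
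- If an annulus of definite modulus surrounds a continuum $C$, then the disk bounded by its outer boundary contains the $(c\operatorname{diam}C)$-neighborhood of $C$, for a definite $c>0$.

**Definition 6.1 (Primitive Solenoids).** Let $\mathcal K^1\supset\mathcal K^2\supset\dots$ be the unions of primitive cycles of little Julia sets with periods $p_n\to\infty$. Then $S=\bigcap\mathcal K^n$ is a *primitive solenoid*.

There may be any number of further renormalizations, of any kind, between two consecutive cycles of the nest. All we ask is that infinitely many renormalizations be primitive.

**Theorem 6.2 (Primitive Little Julia Sets Shrink).** *Let $S=\bigcap\mathcal K^n$ be a primitive solenoid of a polynomial. There is a number $\mu'>0$ with the following property. For large $n$, every component $K$ of $\mathcal K^n$ lies in a topological disk $V_K$ such that*
$$V_K\cap\mathcal K^n=K,\qquad \operatorname{mod}(V_K\setminus K)\ge\mu',$$
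*and the largest diameter of these disks tends to zero as $n\to\infty$. In particular, $S$ is a Cantor set on which $f$ is minimal.*

PROOF. First consider admissible cycles of a fixed polynomial $f$, with periods $p\to\infty$, all of whose members meet $J$. We use the notation of Corollary 5.2. By Theorem 2.3, $\operatorname{mod}(W_j'\setminus K_j)\ge\mu/D$. By (1), $f^k(W_j')\subset W_{j+k}$ for $0\le k\le p$, and none of these sets contains $J$.

So the largest disk in $W_j'$ which is centered on $J$ has radius tending to zero, uniformly in $j$. Let $V_{K_j}$ be the disk bounded by the core curve of $W_j'\setminus K_j$. It meets $J$ and is surrounded within $W_j'$ by an annulus of definite modulus. Hence its diameter tends to zero, and it has the required properties.

In the general case, choose $m$ so large that all critical points in $\mathcal K^m$ belong to $S$. Let $K$ be a component of $\mathcal K^m$, and straighten the polynomial-like restriction of $f^{p_m}$ around $K$. The critical values of this restriction are forward images of critical points in $S$, so they lie in $S\cap K$.

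For large $n$, the components of $\mathcal K^n$ within $K$ thus become an admissible cycle of period $p_n/p_m$ for the straightened polynomial. Their boundaries lie in its Julia set. We apply the first part and carry the disks back by the quasiconformal conjugacy. There are only finitely many choices of $K$.

Finally, $f$ permutes the components of each $\mathcal K^n$ cyclically, and their diameters tend to zero. So $S$ is a minimal Cantor set. □

REMARK. The proof uses only a polynomial-like restriction. The theorem therefore applies equally to nested primitive little Julia sets of rational maps and of entire functions.

**Theorem 6.3 (Local Connectivity and Trivial Fibers).** *Let $f$ be a polynomial of any degree such that every critical point eventually maps into a primitive solenoid. Then the Julia set is locally connected and all its fibers are trivial.*

REMARK. Different critical points may fall into the same solenoid or into different ones, and they need not belong to a solenoid themselves.

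PROOF. All critical orbits are bounded, so $J$ is connected. By minimality, any two solenoids are equal or disjoint. The closure $P$ of the postcritical set therefore consists of finitely many disjoint solenoids and finitely many further points. Fix $\varepsilon>0$.

*Neighborhoods with small pull-backs.* For each of these solenoids, choose a deep cycle of its nest, and let $\mathcal K$ be the union of the chosen cycles. Given $\delta>0$, we can arrange by Theorem 6.2 that the cycles are disjoint, that all disks $V_K$ have diameter less than $\delta$, and that $V_K\setminus K$ misses $P$.

Let $V_K'$ be the disk bounded by the core curve of $V_K\setminus K$. By pulling back thin polynomial-like neighborhoods along the cycles, we find disjoint disks $U_K$ with $K\subset U_K\subset V_K'$ such that the component of $f^{-1}(U_{f(K)})$ around $K$ lies in $U_K$.

We claim that, if $\delta$ is small enough, all components of all iterated preimages of the $U_K$ have diameter less than $\varepsilon$. Such a component contains a unique component $C$ of the corresponding preimage of $K$. Let $s\ge0$ be minimal such that $K''=f^s(C)$ is a component of $\mathcal K$. Our component lies in the pull-back $\widetilde V'$ of $V'_{K''}$ under $f^s$ around $C$. Let $\widetilde V$ be the corresponding pull-back of $V_{K''}$.

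The sets $C,f(C),\dots,f^{s-1}(C)$ are disjoint, and $V_{K''}\setminus K''$ misses $P$. So $f^s\colon\widetilde V\to V_{K''}$ has degree at most $2^{d-1}$, and the annulus between $\widetilde V'$ and $\partial\widetilde V$ has modulus at least $\mu'/2^d$.

If $\operatorname{diam}\widetilde V'\ge\varepsilon$, then $\widetilde V$ contains a disk of radius $c\varepsilon$ centered on $J$. The image of this disk under $f^s$ has diameter less than $\delta$, which is impossible for small $\delta$. This proves the claim.

Choose $k$ with $f^k(P)\subset\mathcal K$, and put
$$Z=f^{-k}(\mathcal K),\qquad U=f^{-k}\Bigl(\bigcup U_K\Bigr).$$
Then $Z$ is a finite union of disjoint full continua which contains $P$, and $U$ is a neighborhood of $Z$.

*Continuity of the Böttcher map.* We may assume that $f$ is monic. Let $\psi$ be the covering of the basin of infinity by the right half plane, with period $2\pi i$ and $\psi(dw)=f(\psi(w))$. Let
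$$Y=\{0<\operatorname{Re}w\le1,\ 0\le\operatorname{Im}w\le2\pi\},\qquad Y_0=Y\setminus\psi^{-1}(U).$$
The set $Y_0$ is non-empty when $\delta$ is small. Let $\varpi\colon\mathbb D\to\mathbb C\setminus Z$ be a universal covering, and let $\tilde\psi$ be a lift of $\psi$.

We first show that $\tilde\psi(Y_0)$ is relatively compact in $\mathbb D$. Every component of $Z$ contains a point which eventually maps to a repelling cycle, and hence the landing point of an external ray. Removing one such ray for each component from $\mathbb C\setminus Z$ leaves a simply connected domain $X_0$. These rays cut $Y$ into finitely many pieces, and $\tilde\psi$ maps each piece into the closure of one sheet over $X_0$.

Every point of $\mathbb C\setminus Z$ has a small neighborhood which meets $X_0$ in at most two components. So the part of a closed sheet over a compact set is compact. Since $\psi(Y_0)$ is relatively compact in $\mathbb C\setminus Z$, it follows that $\tilde\psi(Y_0)$ lies in a compact disk $\Delta\subset\mathbb D$.

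For $n\ge0$ and $m\in\mathbb Z$, let $Y_{n,m}=d^{-n}(Y+2\pi im)$. Since $P\subset Z$, there is a holomorphic map $\theta_{n,m}\colon\mathbb D\to\mathbb C$ with
$$f^n\circ\theta_{n,m}=\varpi,\qquad \theta_{n,m}(\tilde\psi(w))=\psi\bigl(d^{-n}(w+2\pi im)\bigr).$$
These maps are locally uniformly bounded. As $n\to\infty$, every limit maps an open set into $J$ and is therefore constant. So $\operatorname{diam}\theta_{n,m}(\Delta)\to0$, uniformly in $m$.

Every component of $Y\setminus Y_0$ has a boundary point in $Y_0$. Its image under $\theta_{n,m}\circ\tilde\psi$ lies in one component of $f^{-n}(U)$, and thus has diameter less than $\varepsilon$. Therefore
$$\limsup_{n\to\infty}\ \sup_m\ \operatorname{diam}\psi(Y_{n,m})\le2\varepsilon .$$
As $\varepsilon$ was arbitrary, $\psi$ extends continuously to the imaginary axis. Hence $J$ is locally connected.

*Fibers.* The set $P$ is totally disconnected and contains no periodic points. It would have to contain every attracting, parabolic or Cremer cycle and the boundary of every Siegel disk. So all cycles of $f$ are repelling. For a polynomial with connected Julia set and without irrationally indifferent cycles, local connectivity of the Julia set is equivalent to triviality of all fibers, by a theorem of Kiwi [Ki]. This completes the proof. □
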